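# The Eyring–Kramers law without a Gibbs measure: nonlinear delay equations and irreversible diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the sharp asymptotics, prefactor included, of the time a nonlinear delay equation with small additive Brownian noise needs to escape from a stable equilibrium over a saddle. The noise may be degenerate, and nothing is assumed about the invariant measure. The prefactor is a Fredholm determinant along the optimal escape path. The result is new even without delay, where it proves the Bouchet–Reygner formula for irreversible diffusions with constant diffusion matrix.

## 1. Introduction

Högele and Pavlyukevich [HP] solved the Kramers problem for scalar *linear* delay equations with power-law Lévy noise, and showed that memory changes the prefactor of the mean exit time. They were motivated by delayed-oscillator models of El Niño, whose basic nonlinear form is the double-well equation of Suarez and Schopf [SS]. For Brownian noise they could quote only the logarithmic law $\varepsilon^2\log\mathbb E\tau\to V$ of Zabczyk [Z] and Lipshutz [Lip]. To my knowledge this is still the best rigorous result for nonlinear delay equations. The optimal paths are derived formally in [SBCD].

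The obstacle is that the invariant measure is unknown, and it is present even without delay.

- The sharp Eyring–Kramers law for crossing a saddle is known for reversible diffusions [BEGK], gradient SPDEs [BG], irreversible diffusions with a Gibbs invariant measure [LMS, LS], and hypoelliptic Langevin dynamics [BLM, LRS, WZ]. All these results use an explicit Gibbs measure.
- For general irreversible diffusions, Bouchet and Reygner [BR] derived a formula by formal WKB calculations.
- Le Peutrec, Michel and Nectoux [LMN] proved a non-Gibbsian formula for elliptic diffusions leaving a domain whose boundary contains no equilibrium. They leave the saddle case open.

We prove the saddle case, for diffusions and delay equations together (Theorem 1). We then derive the Bouchet–Reygner formula from it (Theorem 2). Finally we show that our hypotheses are stable, that nondegeneracy is generic for elliptic diffusions, and that the theorem applies to the Suarez–Schopf equation with weak feedback (Theorem 3). We work in bounded domains, and we do not treat state-dependent noise.

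The proof works in the space of noise paths and never uses a generator or an invariant measure. It combines four known tools:

1. Borell's inequality [Bo] shows that an escape requires the noise to resemble a translate of the optimal control.
2. Lin's method [Lin] expresses escape as the sign of a smooth function of the noise.
3. The likelihood-ratio device of Siegmund and Yakir [SY] removes the translation invariance.
4. Laplace's method on Wiener space [BA] gives the constant. Related formal computations appear in [GSV, SGG].

## 2. Results

Let $r\ge0$, let $\mathcal C=C([-r,0];\mathbb R^d)$ carry the supremum norm $|\cdot|$, and write $x_t=x(t+\cdot)\in\mathcal C$. Consider
$$dX(t)=b(X_t)\,dt+\varepsilon\sigma\,dW(t),\qquad b(\chi)=b_0(\Lambda\chi),\quad \Lambda\chi=\int_{[-r,0]}\mu(d\theta)\chi(\theta).$$
Here $\sigma$ is any $d\times m$ matrix, $\mu$ is a $d'\times d$ matrix of finite signed measures, and $b_0\in C^\infty(\mathbb R^{d'};\mathbb R^d)$. This covers discrete and distributed delays, and $r=0$ gives diffusions.

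Let $D\subset\mathcal C$ be bounded and open, and let $\tau=\inf\{t\ge0:X_t\notin D\}$. For a transition between two attractors, take for $D$ a large ball minus a closed neighbourhood of the target. Since $D$ is bounded, we may assume that $b_0$ has compact support.

The characteristic roots of an equilibrium $x$ are the zeros of $\det\Delta_x(z)$, where $\Delta_x(z)=zI-Db(x)(e^{z\cdot}I)$.

**(H1)** The point $0\in D$ is an equilibrium whose characteristic roots have negative real part.

Let $\mathcal H=L^2(\mathbb R;\mathbb R^m)$, with norm $\|\cdot\|$, and write $k^s=k(\cdot-s)$. For $k\in\mathcal H$, let $x^k$ be the solution of $\dot x=b(x_t)+\sigma k$ that tends to $0$ at $-\infty$. Put
$$\mathcal E=\{k:\ x^k\text{ leaves }D\text{ or does not tend to }0\text{ at }+\infty\},\qquad V=\inf_{k\in\mathcal E}\tfrac12\|k\|^2 .$$
If $\mathcal E\neq\emptyset$, then $V$ is positive and attained (Lemmas 1 and 2). The minimisers are called *instantons*. The next hypothesis says that the cheapest escape is over a saddle.

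**(H2)** The set $\mathcal E$ is nonempty. For each instanton $h$, the path $\varphi=x^h$ stays in $D$ and tends to an equilibrium $x_*\in D$ such that:

- (a) counted with multiplicity, $x_*$ has exactly one characteristic root $\lambda$ with $\operatorname{Re}\lambda\ge0$, and $\lambda>0$;
- (b) $\sigma^T\psi\ne0$, where $\psi$ is the left null vector of $\Delta_{x_*}(\lambda)$;
- (c) one branch of the unstable manifold of $x_*$ stays in $D$ and tends to $0$, and the other leaves $\overline D$.

Fix an instanton and put $L(t)=Db(\varphi_t)$. Lemmas 3 and 6 prove the following facts. We have $h=\sigma^Tp$ for a unique exponentially decaying solution $p$ of
$$-\dot p(t)=\int\mu(d\theta)^T\,Db_0(\Lambda\varphi_{t-\theta})^T\,p(t-\theta).\tag{1}$$
For $k\perp h$, the equation $\dot y=L(t)y_t+\sigma k$ has a unique bounded solution $y^k$. The quadratic form
$$Q(k)=\int_{\mathbb R}p(t)\cdot D^2b(\varphi_t)[y^k_t,y^k_t]\,dt\tag{2}$$
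defines a trace class operator on $h^\perp$, with $Q\le I$ and $Q\dot h=\dot h$.

Call $h$ *nondegenerate* if $\ker(I-Q)=\mathbb R\dot h$. In that case put $\mathcal H_0=\{h,\dot h\}^\perp$ and
$$\boxed{K(h)=\frac1{2\pi}\,\frac{\|\dot h\|}{\|h\|}\,\det\big((I-Q)|_{\mathcal H_0}\big)^{-1/2}.}$$

**(H3)** Up to translation there are finitely many instantons $h_j$, and all are nondegenerate.

To control the mean we must also exclude deeper traps inside $D$.

**(H4)** From each $\chi\in\overline D$, some control $k$ with $\frac12\|k\|^2<V$ makes the solution leave $\overline D$ or tend to $0$.

**Theorem 1.** *Assume (H1)–(H3), and set $\Gamma_\varepsilon=\sum_jK(h_j)\,e^{-V/\varepsilon^2}$. Suppose the unforced orbit of $X_0=\chi$ stays in $D$ and tends to $0$. Then $\Gamma_\varepsilon\tau$ converges in law, as $\varepsilon\to0$, to an exponential variable of mean one. If (H4) also holds, all moments converge. In particular,*
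$$\mathbb E_\chi\tau=\frac{1+o(1)}{\sum_jK(h_j)}\;e^{V/\varepsilon^2}.$$

Theorem 1 needs no smoothness of the quasipotential. When $r=0$ and the quasipotential is smooth along the instanton, the determinant can be evaluated.

**Theorem 2.** *Let $r=0$ and $a=\frac12\sigma\sigma^T$. Assume (H1) and (H2), and let $h$ be an instanton. Suppose $U$ is $C^3$ near $\varphi(\mathbb R)$, with*
$$b\cdot\nabla U+\nabla U\cdot a\nabla U=0,\qquad \nabla U(\varphi(t))=p(t).$$
*Suppose also that $H(t)=\operatorname{Hess}U(\varphi(t))$ has invertible limits $H_\pm$ as $t\to\pm\infty$. Then $h$ is nondegenerate, the improper integral below converges, and*
$$K(h)=\frac{\lambda}{2\pi}\sqrt{\frac{\det H_-}{|\det H_+|}}\;\exp\Big(-\int_{-\infty}^{\infty}\operatorname{div}(b+a\nabla U)(\varphi(t))\,dt\Big).$$

In [BR], $a$ is invertible, $U$ is the quasipotential, and the instanton solves $\dot\varphi=(b+2a\nabla U)(\varphi)$. This is exactly the condition $\nabla U(\varphi)=p$. So Theorems 1 and 2 prove their formula (1.10) for constant $a$, their noise parameter being our $\varepsilon^2$.

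**Theorem 3.**

- *(a) For fixed $\Lambda,\sigma,D$, hypotheses (H1)–(H3) persist under $C^\infty$-small changes of $b_0$, with the equilibria allowed to move. The same holds for (H1)–(H4).*
- *(b) Let $r=0$, let $\sigma$ be invertible, and assume (H1) and (H2). There is a bounded smooth $\vartheta\ge0$ such that $(1+\eta\vartheta)b$ satisfies (H1)–(H3) for every $\eta>0$.*
- *(c) For every $r>0$ and all sufficiently small $|\alpha|$, the Suarez–Schopf equation*
$$dX=\big(X(t)-X(t)^3-\alpha X(t-r)\big)dt+\varepsilon\,dW$$
*satisfies (H1)–(H4) at the equilibrium $\sqrt{1-\alpha}$, with $D=\{-\frac12<\chi<2\}$.*

## 3. Deterministic analysis

A path $x$ is *driven by* a continuous path $\omega$ if $dx=b(x_t)dt+\sigma\,d\omega$. Only the increments of $\omega$ matter. For an interval $J$ and $\kappa\ge0$ put
$$[\omega]_J=\sup_{s,t\in J,\ |t-s|\le1}|\omega(t)-\omega(s)|,\qquad[\omega]_\kappa=\sup_te^{-\kappa|t|}[\omega]_{[t,t+1]},\qquad|y|_\kappa=\sup_te^{-\kappa|t|}|y(t)|.$$
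As a driving path, a control $k$ is identified with its primitive, so $[k]_0\le\|k\|$. We write $\langle k,\omega\rangle=\int k\cdot d\omega$. This is defined by parts when $k$ is smooth and rapidly decaying.

In a linear equation $dy=L(t)y_t\,dt+dF$, subtract $z(t)=F(t)-\int_t^{t+1}F(s)\,ds$ from $y$. The forcing becomes $(L(t)z_t+F(t+1)-F(t))\,dt$. Thus estimates in terms of $|f|_\kappa$ for forcings $f\,dt$ give estimates in terms of $[F]_\kappa$ for forcings $dF$. We use this without further comment.

For linear theory and unstable manifolds we refer to [HV, Chapters 6, 7, 10].

### 3.1 Cheap escapes are close to instantons

**Lemma 1.** *There are $\delta,\eta_0,\gamma_0>0$ and $C_0\ge1$, with $C_0\eta_0\le\delta/2$ and $\{|\chi|\le2C_0\delta\}\subset D$, such that the following holds. Let $x,\tilde x$ be driven by $\omega$ on $J=[u,u']$, with $|x_u|,|\tilde x_u|\le\delta$ and $[\omega]_J\le\eta_0$. Then for $t\in J$,*
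$$|x_t|\le C_0\big(e^{-\gamma_0(t-u)}|x_u|+[\omega]_J\big),\qquad|x_t-\tilde x_t|\le C_0e^{-\gamma_0(t-u)}|x_u-\tilde x_u|.$$

*Proof.* The linearisation at $0$ is exponentially stable. The nonlinear remainder has arbitrarily small Lipschitz constant near $0$. Apply variation of constants and Gronwall's inequality. ∎

Put $B=\{|\chi|<\delta\}$. Starting from $0$ at time $u$ and letting $u\to-\infty$ constructs $x^k$. It is the only solution driven by $k$ with $|x_t|\le\delta$ for all very negative $t$. If it visits $B$ at arbitrarily large times, it tends to $0$.

Say that a path *$\ell$-escapes* if it leaves $D$ or spends a closed time interval of length $\ell$ outside $B$.

**Lemma 2.** *Assume (H1) and $V<\infty$. Let $x^n$ be driven by $w_n+k_n$, with $k_n\in\mathcal H$, and let it $\ell_n$-escape during $[0,T_n]$. Suppose that*
$$\ell_n\to\infty,\qquad|x^n_0|\to0,\qquad[w_n]_{[0,T_n]}\to0.$$
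*If $\limsup\|k_n\|^2\le2V$, then along a subsequence $\|k_n-h^{t_n}\|\to0$, for some instanton $h$ and some $t_n\in[0,T_n]$.*

*Proof.* Consider any such sequence with $\|k_n\|^2\to E<\infty$, without assuming $E\le2V$. Set the forcing to zero outside $[0,T_n]$, and set $x^n=0$ before time $-r$. Let $t_n$ be the first time that $|x^n_t|=\delta$. By Lemma 1, $\|k_n\|_{L^2[0,t_n]}\ge\eta_0/2$ for large $n$.

Along a subsequence, the truncated controls $k_n(t_n+\cdot)$ converge weakly to some $k$. By Arzelà–Ascoli, $x^n(t_n+\cdot)$ converges locally uniformly to a solution driven by $k$. This solution is bounded by $\delta$ at negative times, so it is $x^k$.

*Case 1: $k\in\mathcal E$.* Then $E\ge\|k\|^2\ge2V$. If $E=2V$, then $k$ is an instanton, the convergence is strong, and the discarded part of $k_n$ tends to zero.

*Case 2: $k\notin\mathcal E$.* Then the orbit of $x^k$ has compact closure in $D$ and tends to $0$. Choose $S_n\to\infty$, with $S_n<\ell_n$, so slowly that $x^n$ stays in $D$ until $t_n'=t_n+S_n$ and $|x^n_{t_n'}|\to0$. The $\ell_n$-escape must take place after $t_n'$. Restarting at $t_n'$ gives a sequence of the same kind with limiting energy at most $E-\eta_0^2/4$.

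If $E<2V$, Case 2 would repeat indefinitely, which is impossible. So every such sequence has $E\ge2V$. This excludes Case 2 when $E=2V$. ∎

Applied to a minimising sequence, the lemma shows that instantons exist.

### 3.2 A smooth function that decides escape

Assume (H2), fix an instanton $h$, and put $L_*=Db(x_*)$. Spectral decomposition gives a unit eigenfunction $v\in\mathcal C$ and a bounded functional $\nu$ with $\nu(v)=1$, with the following property. If $\dot y=L_*y_t+f$, then $\nu_t=\nu(y_t)$ and $w_t=y_t-\nu_tv$ satisfy
$$\dot\nu_t=\lambda\nu_t+\psi\cdot f,\qquad|w_t|\le C_1\Big(e^{-\gamma_0(t-T)}|w_T|+\int_T^te^{-\gamma_0(t-s)}|f(s)|\,ds\Big).\tag{3}$$
Here $\psi$ is suitably normalised and $\gamma_0$ is decreased if necessary. Orient $v$ along the branch that leaves $\overline D$. Fix $\gamma>0$ with $4\gamma<\min(\gamma_0,\lambda)$, and let $0\le\kappa\le4\gamma$.

Given $w_T$ and $f=O(e^{\kappa t})$, exactly one solution on $[T,\infty)$ is $O(e^{\kappa t})$. It is given by $\nu_t=-\int_t^\infty e^{\lambda(t-s)}\psi\cdot f\,ds$, and it satisfies
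$$\sup_{t\ge T}e^{-\kappa(t-T)}|y_t|\le C\Big(|w_T|+\sup_{t\ge T}e^{-\kappa(t-T)}|f(t)|\Big).\tag{4}$$
By a Neumann series, existence, uniqueness and (4) persist when $L_*$ is replaced by a time-dependent operator within a small distance $\eta$ of it. Take also $2\eta\max(|\psi|,C_1)\le\lambda/2$. Fix $T_0$ with $|L(t)-L_*|\le\eta/2$ for $t\ge T_0$. Then (4) holds for $L(t)$, uniformly in $T\ge T_0$.

Let $y^\beta$ vanish before $T_0-r-1$, be $C^1$ up to $T_0$, satisfy $y^\beta_{T_0}=v$, and solve $\dot y=L(t)y_t$ afterwards. Then $\beta=\dot y^\beta-L(t)y^\beta_t$ is bounded and has compact support.

**Lemma 3.** *If $[F]_\kappa<\infty$, there is a unique pair $(y,g_1)$, with $|y|_\kappa<\infty$ and $g_1\in\mathbb R$, such that*
$$dy=L(t)y_t\,dt+dF-g_1\beta\,dt\quad\text{on }\mathbb R.$$
*It satisfies $|y|_\kappa+|g_1|\le C[F]_\kappa$. There is a solution $p_0=O(e^{-4\gamma|t|})$ of (1) such that $g_1=\int p_0\cdot f$ whenever $dF=f\,dt$ and $\int e^{-4\gamma|t|}|f|<\infty$.*

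*Proof.* Near $-\infty$, $L(t)$ is a small perturbation of the stable operator $Db(0)$. A Neumann series, followed by Gronwall's inequality, gives a unique solution $y^0$ on $(-\infty,T_0]$ with $g_1=0$ and the required growth. By (4), there is a unique $g_1$ such that the solution starting from $y^0_{T_0}-g_1v$ has the required growth on $[T_0,\infty)$. Join it to $y^0-g_1y^\beta$. This proves existence, uniqueness and the bound.

The bound with $\kappa=4\gamma$ gives $|g_1|\le C\int e^{-4\gamma|t|}|f|$, so $p_0$ exists by duality. For $y\in C_c^\infty$, uniqueness gives $\int p_0\cdot(\dot y-L(t)y_t)=0$. This is (1). ∎

Write $y^\xi$ and $g_1(\xi)$ for the solution with $F=\sigma\xi$.

**Lemma 4.** *For small $[\xi]_0$, the equation*
$$d\hat x=b(\hat x_t)\,dt+\sigma h\,dt+\sigma\,d\xi-g\beta\,dt$$
*has a unique solution $(\hat x,g)$ uniformly close to $(\varphi,0)$. It depends smoothly on $\xi$, and*
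$$g(\xi)=g_1(\xi)+\tfrac12\int p_0\cdot D^2b(\varphi_t)[y^\xi_t,y^\xi_t]\,dt+O\big([\xi]_0[\xi]_\gamma^2\big).$$

*Proof.* The pair $(z,g)$, with $z=\hat x-\varphi$, solves the problem of Lemma 3 with
$$dF=\sigma\,d\xi+n(z)\,dt,\qquad n(z)(t)=b(\varphi_t+z_t)-b(\varphi_t)-L(t)z_t.$$
The implicit function theorem with $\kappa=0$ gives a smooth, locally unique solution with $|z|_0\le C[\xi]_0$. With $\kappa=\gamma$, Lemma 3 gives $|z-y^\xi|_\gamma\le C|z|_0|z|_\gamma$. Hence $|z|_\gamma\le C[\xi]_\gamma$ and $|z-y^\xi|_\gamma\le C[\xi]_0[\xi]_\gamma$. By Taylor's formula,
$$\big|n(z)-\tfrac12D^2b(\varphi_t)[y^\xi_t,y^\xi_t]\big|_{2\gamma}\le C[\xi]_0[\xi]_\gamma^2.$$
Now apply Lemma 3 with $\kappa=2\gamma$. ∎

**Lemma 5.** *There are $\rho_1,C_2>0$ with the following property. Suppose $[\xi]_0\le\rho_1$ and $g=g(\xi)\ne0$, and put $S=C_2(1+|\log|g||)$. Let $x$ be driven by $h+\xi$ on $[u,\infty)$, where $u\le-S$ and $x_u\in B$.*

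- *(i) If $g>0$, then $x$ leaves $D$ before time $S$.*
- *(ii) If $g<0$, then $x$ stays in $D$, and $x_t\in B$ whenever $t\ge u+C_2$ and $|t|\ge S$.*

*Proof.* Otherwise take counterexamples with $\rho_1=1/n$ and $C_2=n$, and with $g$ of constant sign. Then $g\to0$ and $|\hat x-\varphi|_0\to0$. The difference $y=x-\hat x$ solves
$$\dot y=\tilde L(t)y_t+g\beta,\qquad\tilde L(t)=\int_0^1Db(\hat x_t+sy_t)\,ds.$$
Fix $T_-$, to the left of the support of $\beta$, so negative that Lemma 1 applies to $x$ and $\hat x$ on $[u,T_-]$. On this interval $x$ stays in $D$, and it lies in $B$ after a bounded time. Since $u\le-n(1+|\log|g||)$, we also get $|y_{T_-}|=o(|g|)$. Gronwall's inequality on $[T_-,T_0]$ gives $y/g\to y^\beta$ there. In particular $y_{T_0}/g\to v$.

Fix $\rho_2>0$ so small that:

- the $2\rho_2$-neighbourhood of the orbit of $\varphi$ lies in $D$;
- $|\tilde L(t)-L_*|\le\eta$ for large $n$, whenever $t\ge T_0$ and $|y_t|\le\rho_2$;
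- every unforced solution within $\rho_2$ of $x_*$ at all negative times lies on the local unstable manifold, which is a graph over $\mathbb Rv$.

Let $t_1$ be the first time after $T_0$ with $|y_t|=\rho_2$. On $[T_0,t_1]$ apply (3) with $f=(\tilde L-L_*)y_t$. The function $N(t)=C_1(|w_{T_0}|+\int_{T_0}^t|f|)$ dominates $|w_t|$, and $N(T_0)<|\nu_{T_0}|$. As long as $N\le|\nu_t|$, we have $|f|\le2\eta|\nu_t|$, and so
$$\tfrac{d}{dt}|\nu_t|\ge\tfrac\lambda2|\nu_t|\ge\dot N .$$
Therefore $|w_t|\le|\nu_t|$ up to time $t_1$, the sign of $\nu_t$ is that of $g$, and $t_1=O(1+|\log|g||)$. Gronwall's inequality also gives $t_1\to\infty$.

Along a subsequence, $x(t_1+\cdot)$ converges locally uniformly to an unforced solution $\bar x$. It stays within $\rho_2$ of $x_*$ at negative times, and $\nu(\bar x_0-x_*)$ is nonzero with the sign of $g$. So $\bar x$ is the corresponding branch of the unstable manifold.

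If $g>0$, then $\bar x$ leaves $\overline D$, so $x$ leaves $D$ by time $t_1+O(1)$. If $g<0$, then $x$ stays in $D$ and enters $B$ by time $t_1+O(1)$, after which Lemma 1 applies. In both cases the conclusion holds for large $n$, a contradiction. ∎

**Lemma 6.** *There is $c>0$ with $h=c\,\sigma^Tp_0$. The function $h$ is smooth, and all its derivatives are $O(e^{-4\gamma|t|})$. Put $p=cp_0$ and $G=cg$, and define $Q(\xi)$ by (2) using $y^\xi$. Then*
$$G(\xi)=\langle h,\xi\rangle+\tfrac12Q(\xi)+O\big([\xi]_0[\xi]_\gamma^2\big).\tag{5}$$
*On $h^\perp$ the form $Q$ is trace class, $Q\le I$ and $Q\dot h=\dot h$.*

*Proof.* Suppose $\sigma^Tp_0=0$. For $k=\sigma^T\psi\,1_{[T,T+1]}$, Lemma 3 then shows that the solution of $\dot y=L(t)y_t+\sigma k$ vanishing before $T$ is bounded, uniformly in $T$. Letting $T\to\infty$ gives a bounded solution for $L_*$ with $\nu_0=0$ and $\dot\nu_t=\lambda\nu_t+|\sigma^T\psi|^21_{[0,1]}$. This contradicts (H2)(b).

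Hence $\{k:g(k)=0\}$ is a smooth hypersurface near $0$ in $\mathcal H$. On it $\hat x=x^{h+k}$, so $h+k\in\mathcal E$. By Lagrange's rule, $h=c\,\sigma^Tp_0$ with $c\neq0$. For small $s>0$ we have $(1-s)h\notin\mathcal E$, so Lemma 5 forces $g(-sh)<0$. Thus $c>0$.

Smoothness and decay follow by differentiating (1) and $\dot\varphi=b(\varphi_t)+\sigma\sigma^Tp$ in turn. Any decaying solution $\tilde p$ of (1) satisfies $\int\tilde p\cdot f=(\int p_0\cdot f)(\int\tilde p\cdot\beta)$ for bounded $f$, by Lemma 3 and integration by parts. So $p$ is unique.

A path with $[\xi]_\gamma<\infty$ is a $[\cdot]_{2\gamma}$-limit of its truncated piecewise linear interpolations. So $cg_1(\xi)=\langle h,\xi\rangle$, and Lemma 4 gives (5).

The maps $k\mapsto\Lambda y^k_t\in\mathbb R^{d'}$ are bounded on $\mathcal H$, uniformly in $t$. So (2) is an integral of forms of rank at most $d'$ and norm $O(|p(t)|)$, and it is trace class. The second-order condition for the minimum of $\|h+k\|^2$ on $\{G=0\}$ is $Q\le I$ on $h^\perp$.

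Finally, $G(h^s-h)=0$ for small $s$, because $\varphi(\cdot-s)$ solves the equation of Lemma 4 with $g=0$. Differentiating twice gives $Q(\dot h)=-\langle h,\ddot h\rangle=\|\dot h\|^2$. Since $\dot h\perp h$ and $Q\le I$, this implies $Q\dot h=\dot h$. ∎

## 4. The escape probability per unit time

Assume (H1)–(H3). Let $W$ be a two-sided Brownian motion, and put
$$\omega=\varepsilon W,\qquad\ell=\lceil\log^2\varepsilon\rceil,\qquad M=\ell^3,\qquad R=\ell^4 .$$
Let $\rho=\rho_\varepsilon\to0$ satisfy $\rho\ge\sqrt\varepsilon$. Write $\xi^J$ for the path that has the increments of $\xi$ on $J$ and no increments elsewhere.

We need two Gaussian facts. First, by Fernique's theorem, $\mathbb E\exp(c[W]_\gamma^2)<\infty$ for some $c>0$.

Second, let $\mathcal H'\subset h^\perp$ be closed and of finite codimension. Let $W'$ be $W$ with its components orthogonal to $\mathcal H'$ removed. Let $(e_i,q_i)$ be an orthonormal eigenbasis, with eigenvalues, of the form $Q$ on $\mathcal H'$. Then
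$$Q(W')=\sum_iq_i\langle e_i,W\rangle^2\quad\text{a.s.}\tag{6}$$
Indeed, by the interpolation used in Lemma 6, $\Lambda y_t^{W'}$ is a Wiener integral. So it equals $\sum_i\langle e_i,W\rangle\Lambda y_t^{e_i}$ in $L^2(\mathbb P)$, with variance bounded in $t$. Insert this in (2).

If all $q_i<1$, then (6) gives $\mathbb Ee^{Q(W')/2}=\det((I-Q)|_{\mathcal H'})^{-1/2}$, and $e^{Q(W')/2}$ has a finite moment of some order greater than one.

Fix $h=h_j$ and introduce the likelihood ratios
$$Z_s=\exp\big(\varepsilon^{-2}(\langle h^s,\omega\rangle-V)\big).$$
For an interval $J$, let $E_\pm(J,\rho)$ be the event that $\xi=\omega-h$ satisfies
$$[\xi]_J\le\rho,\qquad[\xi]_\gamma\le\rho,\qquad G(\xi^J)\ge\pm\varepsilon^3 .$$

**Proposition 7.** *Uniformly over intervals with $[-M/2,M/2]\subset J\subset[-2R,2R]$,*
$$\mathbb E\Big[1_{E_\pm(J,\rho)}\frac{Z_0}{\int_{-1}^1Z_s\,ds}\Big]=(1+o(1))\,K(h)\,e^{-V/\varepsilon^2}.$$

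*Proof.* It suffices to treat an arbitrary choice $J=J_\varepsilon$. By the Cameron–Martin formula, the factor $Z_0$ replaces $\omega$ by $h+\varepsilon W$. Since $\langle h^s,h\rangle=2V-\frac12\|h^s-h\|^2$, the substitution $s=\varepsilon u$ turns the denominator into $\varepsilon\,e^{V/\varepsilon^2+\langle h,W\rangle/\varepsilon}\,\mathcal D_\varepsilon$, where
$$\mathcal D_\varepsilon=\int_{|u|\le1/\varepsilon}\exp\Big(\frac{\langle h^{\varepsilon u}-h,W\rangle}\varepsilon-\frac{\|h^{\varepsilon u}-h\|^2}{2\varepsilon^2}\Big)du .$$
Write $W=W^\perp+\varepsilon y\,h/\|h\|^2$. The variable $\varepsilon y=\langle h,W\rangle$ is $N(0,\|h\|^2)$ and independent of $W^\perp$. So $e^{V/\varepsilon^2}$ times our expectation equals
$$\frac1{\sqrt{2\pi}\,\|h\|}\;\mathbb E\int_{\mathbb R}1_{\mathcal N}\,1_{\{G(\varepsilon W^J)\ge\pm\varepsilon^3\}}\,\frac{e^{-y-\varepsilon^2y^2/(2\|h\|^2)}}{\mathcal D_\varepsilon}\,dy,\tag{7}$$
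where $\mathcal N=\{\varepsilon[W]_J\le\rho,\ \varepsilon[W]_\gamma\le\rho\}$. Put
$$z=y+\tfrac12Q(W^\perp),\qquad\zeta=\langle\dot h,W^\perp\rangle/\|\dot h\|,\qquad\Theta=1+[W^\perp]_\gamma^2 .$$
Then $|Q(W^\perp)|+\zeta^2\le C\Theta$. For almost every $(W^\perp,z)$, the event $\mathcal N$ holds for all small $\varepsilon$, because $[W]_{[-2R,2R]}=O(\sqrt{\log R})$ a.s. In the following estimates, $o(1)$ is bounded by a deterministic quantity tending to zero.

*The constraint.* On $\mathcal N$ we have $\varepsilon^2|y|\le C\rho$, so $(\varepsilon y)^2\le C\rho|y|$. Also $[W-W^J]_{2\gamma}\le Ce^{-\gamma M/2}[W]_\gamma$, and $e^{-\gamma M/2}$ is smaller than any power of $\varepsilon$. Use (5) together with the bounds
$$|\langle h,\xi\rangle|\le C[\xi]_{2\gamma},\qquad|Q(\xi,\xi')|\le C[\xi]_\gamma[\xi']_{2\gamma}.$$
On $\mathcal N$ this gives
$$\varepsilon^{-2}G(\varepsilon W^J)=z+o(1)(|z|+\Theta).$$
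So the product of the indicators in (7) tends to $1_{\{z>0\}}$ almost everywhere. Where this product is nonzero, $z\ge-o(1)\Theta$. Hence $e^{-z}\le e^{-|z|+o(1)\Theta}$ there.

*The denominator.* On $\mathcal N$, for $|u|\le1/\varepsilon$,
$$\varepsilon^{-1}\langle h^{\varepsilon u}-h,W\rangle=-u\|\dot h\|\zeta+O(\rho u^2),\qquad cu^2\le\varepsilon^{-2}\|h^{\varepsilon u}-h\|^2\le u^2\|\dot h\|^2 .$$
The last upper bound is also the limit for fixed $u$. By dominated convergence,
$$\mathcal D_\varepsilon\to\sqrt{2\pi}\,\|\dot h\|^{-1}e^{\zeta^2/2}.$$
On $\mathcal N$ we have $\varepsilon|\zeta|\le C\rho$, so the range of integration contains the unit interval centred at $-\zeta/\|\dot h\|$. Integrating over that interval gives $\mathcal D_\varepsilon\ge c\,e^{\zeta^2/2-o(1)\Theta}$.

*The limit.* Let $W^0$ be $W'$ for $\mathcal H'=\mathcal H_0$. Since $Q\dot h=\dot h$, formula (6) gives $Q(W^\perp)-\zeta^2=Q(W^0)$. For any fixed $c'>0$ and small $\varepsilon$, the integrand of (7) is therefore at most
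$$Ce^{-|z|}\exp\big(\tfrac12Q(W^0)+c'\Theta\big).$$
For small $c'$ this is integrable, by nondegeneracy, Fernique's theorem and Hölder's inequality. Hence (7) converges to
$$\frac{\|\dot h\|}{2\pi\|h\|}\;\mathbb Ee^{Q(W^0)/2}\int_0^\infty e^{-z}dz=K(h).\qquad∎$$

Now let $I$ be a compact interval with $M\le|I|\le R$, and let $J$ be its closed $M$-neighbourhood. Call $(j,t)$ a *match* if $t\in I$ and $[\omega-h_j^t]_J\le\rho$. Put
$$G_{j,t}=G_j\big((\omega(t+\cdot)-h_j)^{J-t}\big),$$
where $G_j$ is the function $G$ attached to $h_j$. Define two events:

- $A^+(I)$: some match $(j,t)$ has $G_{j,t}\ge\varepsilon^3$.
- $A^-(I)$: some match $(j,t)$ has $G_{j,t'}\ge-\varepsilon^3$ for all $|t'-t|\le\rho^{1/3}$.

Both are closed conditions on the increments of $\omega$ in $J$.

Moreover $A^+(I)\subset A^-(I)$. To see this, start a solution from $0$ at the left end of $J$. On $A^+(I)$ it leaves $D$ during $J$, by Lemma 5(i), since $S=O(|\log\varepsilon|)\ll M$. Lemma 5(ii) then excludes $G_{j,t'}<-\varepsilon^3$.

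**Proposition 8.** $\mathbb P(A^\pm(I))=(1+o(1))\,|I|\,\Gamma_\varepsilon$.

*Proof.* Let $\Pi_{j,t}=Z_t/\int_{t-1}^{t+1}Z_s\,ds$, formed with $h_j$. Let $E^{j,t}_\pm(\rho)$ be the event that $\omega(t+\cdot)$ lies in $E_\pm(J-t,\rho)$, again for $h_j$.

*Lower bound.* The function $s\mapsto[h_i-h_j^s]_0$ is continuous and bounded away from zero at infinity. It vanishes only when $i=j$ and $s=0$. So for small $\varepsilon$, all matches have the same $j$, and their times form a set of diameter at most $1$. The integral of $\Pi_{j,t}$ over such a set is at most $1$. Therefore
$$1_{A^+(I)}\ge\sum_j\int_I1_{E^{j,t}_+(\rho)}\Pi_{j,t}\,dt .$$
Take expectations, and use stationarity and Proposition 7.

*Upper bound.* Let $\mathcal O$ be the event that $[\omega]_{[u,u+1]}\le1+\operatorname{dist}(u,J)$ whenever $(u,u+1)$ misses $J$. It is independent of $A^-(I)$, and $\mathbb P(\mathcal O)\to1$.

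On $A^-(I)\cap\mathcal O$, take a match $(j,t)$ as in the definition of $A^-(I)$. Then $[\omega(t+\cdot)-h_j]_\gamma\le C\rho$. Hence $E_-^{j,t'}(\rho^{1/4})$ holds for all $|t'-t|\le\rho^{1/3}$. Also, for $|s-t|\le2$,
$$\varepsilon^2\log Z_s=V-\tfrac12\|h_j^s-h_j^t\|^2+O(\rho),$$
and $\|h_j^s-h_j^t\|$ is comparable to $|s-t|$. Comparing with the range $|s-t|\le\rho^{1/2}$, we find
$$\frac{\int_{\rho^{1/3}\le|s-t|\le2}Z_s\,ds}{\int_{|s-t|\le\rho^{1/3}}Z_s\,ds}\le C\rho^{-1/2}e^{-c\rho^{2/3}/\varepsilon^2}\to0 .$$
Thus $\int_{|t'-t|\le\rho^{1/3}}\Pi_{j,t'}\,dt'\ge1-o(1)$, and
$$(1-o(1))\,1_{A^-(I)\cap\mathcal O}\le\sum_j\int_{\operatorname{dist}(t',I)\le1}1_{E_-^{j,t'}(\rho^{1/4})}\Pi_{j,t'}\,dt' .$$
Take expectations and apply Proposition 7 with $\rho^{1/4}$ in place of $\rho$. ∎

## 5. Proof of Theorem 1

**Choice of $\rho$.** Put $\delta_\varepsilon=C_0(\delta e^{-\gamma_0\ell}+\sqrt\varepsilon+\sqrt{2V/\ell})$, which tends to $0$. By Lemma 2 there is $\rho=\rho_\varepsilon\to0$, with $\rho\ge2\sqrt\varepsilon$, such that the following holds for small $\varepsilon$.

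$(*)$ Let $x$ be driven by $w+k$, with $[w]_{[u,u']}\le\sqrt\varepsilon$, $\|k\|^2\le2V$ and $|x_u|\le\delta_\varepsilon$. If $x$ $\ell$-escapes during $[u,u']$, then $\|k-h_j^t\|\le\rho/2$ for some $j$ and some $t\in[u-\ell,u'+\ell]$.

**The good event.** Borell's inequality [Bo] implies the following. If a set has Wiener measure at least $\frac12$, then its sum with the Cameron–Martin ball of radius $s$ has measure at least $1-e^{-s^2/2}$. Consequently, on any interval $J'$ of length $3R$, outside an event of probability at most $e^{-V/\varepsilon^2}$,
$$\omega=w+k\quad\text{with}\quad[w]_{J'}\le\sqrt\varepsilon,\quad\|k\|^2\le2V.\tag{8}$$

Fix $s>0$, and put
$$N=\lceil s/(R\Gamma_\varepsilon)\rceil+2,\qquad I_n=[nR+M,(n+1)R-M],\qquad I_n'=[nR-M,nR+M].$$
Let $\mathcal G$ be the event that $[\omega]_{[0,2R]}\le\sqrt\varepsilon$ and that, for all $0\le n\le N+1$:

- (8) holds on $[(n-1)R,(n+2)R]$;
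- $A^-(I_n')$ does not occur;
- $A^-(I_n)\setminus A^+(I_n)$ does not occur.

For each $n$, each of these conditions fails with probability $o(R\Gamma_\varepsilon)$. This follows from Proposition 8, since $R\to\infty$ and $M/R\to0$. So $\mathbb P(\mathcal G)\to1$.

The events $A^+(I_n)$ depend on the increments in the blocks $[nR,(n+1)R]$. They are therefore independent, and they have a common probability $(1+o(1))R\Gamma_\varepsilon$. Let $n_*$ be the first $n\ge0$ for which $A^+(I_n)$ occurs. Then $R\Gamma_\varepsilon n_*$ converges in law to an exponential variable of mean one.

**Comparison of $\tau$ with $n_*$.** Work on $\mathcal G$, with $|X_0|\le\delta$. Let $\theta\le\tau$ be the first time by which $X$ has $\ell$-escaped. Lemma 1 gives $\theta>2R$. Before $\theta$, the process visits $B$ in every closed interval of length $\ell$. We claim that
$$\theta\le NR\quad\Longrightarrow\quad\theta>n_*R+\ell.\tag{9}$$

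Let $\theta\in[nR,(n+1)R]$ with $2\le n<N$, and use (8) on $[(n-1)R,(n+2)R]$. Divide $[\theta-3\ell^2,\theta-\ell^2]$ into $\ell$ intervals of length $2\ell$. On one of them $\int|k|^2\le2V/\ell$. The process visits $B$ in the first half of that interval. By Lemma 1, $|X_u|\le\delta_\varepsilon$ at its right end $u$.

By $(*)$, there are $j$ and $t$ with $|t-\theta|\le4\ell^2$ and $[\omega-h_j^t]_{[(n-1)R,(n+2)R]}\le\rho$. So $(j,t)$ is a match for some $I\in\{I_n',I_n,I_{n+1}'\}$. The corresponding window $J$ contains $\theta$. The process visits $B$ during the first $\ell$ time units of $J$, and these precede $\theta$.

Suppose $G_{j,t'}<-\varepsilon^3$ for some $|t'-t|\le\rho^{1/3}$. By Lemma 5(ii), $X$ then stays in $D$ for the rest of $J$, and it is outside $B$ only for intervals of length $O(|\log\varepsilon|)<\ell$. This contradicts the definition of $\theta$.

So $A^-(I)$ occurs. On $\mathcal G$ this forces $I=I_n$, and $A^+(I_n)$ occurs. Hence $n_*\le n$ and $\theta\ge nR+M-4\ell^2$. This proves (9).

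It follows that $\tau\ge\min(n_*,N)R$. If $n_*<N$, it also follows that $X$ visits $B$ during $[n_*R,n_*R+\ell]$. Lemma 5(i) then gives $\tau\le(n_*+1)R$. Therefore
$$\mathbb P_\chi(\Gamma_\varepsilon\tau>s)\to e^{-s}\quad\text{uniformly in }|\chi|\le\delta.\tag{10}$$
From any $\chi$ as in the theorem, with probability tending to one, $X$ is in $B$ at some fixed time before $\tau$. The Markov property of the segment process gives the limit law.

**Moments.** Assume (H4). Let $\mathcal K$ be the closure of the image of $\overline D$ under the unforced flow at time $r+1$. It is compact by Arzelà–Ascoli. By (H4) and continuity, there are finitely many controls, of bounded duration and of cost at most some $V'<V$, with the following property. Every point of a neighbourhood of $\mathcal K$ is sent into $B$ or out of $\overline D$ by one of them, and also by every driving path in a fixed uniform tube around it.

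By the Cameron–Martin formula, each tube has probability at least $\frac12e^{-V'/\varepsilon^2}$ for small $\varepsilon$. So from any $\chi\in D$, the process reaches $B\cup D^c$ within a fixed time with probability at least $\frac14e^{-V'/\varepsilon^2}$. By iteration, it does so before time $1/\Gamma_\varepsilon$ with probability tending to one, uniformly in $\chi$.

Together with (10), this gives $\sup_{\chi\in D}\mathbb P_\chi(\Gamma_\varepsilon\tau>2)\le\frac12$ for small $\varepsilon$. The Markov property gives $\mathbb P_\chi(\Gamma_\varepsilon\tau>2n)\le2^{-n}$. Hence all moments converge. ∎

## 6. Proof of Theorem 2

Put $\mathcal B(t)=\sum_ip_i(t)\operatorname{Hess}b_i(\varphi(t))$, so that $Q(k)=\int y^k\cdot\mathcal By^k\,dt$. Differentiating the equation for $U$ twice gives
$$\dot H+L^TH+HL+2HaH+\mathcal B=0.\tag{11}$$
Let $L_\pm=L(\pm\infty)$. Taking limits in (11),
$$L_\pm^TH_\pm+H_\pm L_\pm+2H_\pm aH_\pm=0.\tag{12}$$
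So $L^\sharp=L+2aH$ has the limits $-H_\pm^{-1}L_\pm^TH_\pm$.

**Nondegeneracy.** For $k\perp h$, the solution $y=y^k$ tends to zero at $\pm\infty$, because $L_\pm$ are hyperbolic and $k\in L^2$. Integrating $\frac d{dt}(y\cdot Hy)$ and using (11) gives
$$\|k\|^2-Q(k)=\int|k-\sigma^THy|^2dt .$$
If this vanishes, then $\dot y=L^\sharp y$. The matrix $L^\sharp(+\infty)$ is hyperbolic with exactly one stable eigenvalue. So the decaying solutions form a line, and $h$ is nondegenerate.

**Replacing the constraint $\dot h$.** Let $n\in\mathcal H$ satisfy $\langle n,\dot h\rangle\ne0$. Let $d_n$ be the density of $(\langle h,W\rangle,\langle n,W\rangle)$ at the origin. We claim that
$$K(h)=|\langle n,\dot h\rangle|\;d_n\;\mathbb E\big[e^{Q(W)/2}\,\big|\,\langle h,W\rangle=\langle n,W\rangle=0\big].\tag{13}$$
The right side is unchanged by scaling $n$ or adding a multiple of $h$. So assume $n\perp h$ and $\|n\|=1$. Then $d_n=1/(2\pi\|h\|)$. The orthogonal projection of $\{h,n\}^\perp$ onto $\mathcal H_0$ preserves the form $I-Q$, and its Jacobian is $|\langle n,\dot h\rangle|/\|\dot h\|$. So the two Fredholm determinants differ by the square of this factor, and (6) gives (13).

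We take $n=h1_{(-\infty,T]}$ and let $T\to\infty$. Let $Y$ be the Gaussian solution of $dY=LY\,dt+\sigma\,dW$ started at $-\infty$. It coincides with $y^W$ when $\langle h,W\rangle=0$. Since $d(p\cdot Y)=h\cdot dW$, we have $\langle n,W\rangle=p(T)\cdot Y(T)$.

**The past.** Let $\varrho_T(y)$ be the density of $Y(T)$ at $y$, multiplied by
$$\mathbb E\Big[\exp\Big(\tfrac12\int_{-\infty}^TY\cdot\mathcal BY\,dt\Big)\,\Big|\,Y(T)=y\Big].$$
By (12), $H_-^{-1}$ solves the Lyapunov equation for $L_-$. So $\operatorname{Cov}Y(S)\to H_-^{-1}$ as $S\to-\infty$. In particular $H_->0$ and the densities exist.

Given $Y(S)=y$, the variables $Y(t)$, $t\le S$, are Gaussian with mean $O(|y|)$ and bounded variance. Since $\int_{-\infty}^S|\mathcal B|\to0$, Jensen's inequality gives
$$\tilde\varrho_S(y):=\varrho_S(y)\,e^{y\cdot H(S)y/2}=c_-e^{o(1)(1+|y|^2)},\qquad c_-=(2\pi)^{-d/2}\sqrt{\det H_-}.$$
By Itô's formula and (11),
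$$\tfrac12Y\cdot\mathcal BY\,dt=-\tfrac12d(Y\cdot HY)+\operatorname{tr}(aH)\,dt+\sigma^THY\cdot dW-\tfrac12|\sigma^THY|^2dt .$$
By Girsanov's theorem for linear equations, the last two terms change $L$ into $L^\sharp$ on $[S,T]$. Under the new law, $Y(T)=\Psi Y(S)+\Xi$. Here $\Psi$ is the propagator of $L^\sharp$, with $\det\Psi=\exp\int_S^T\operatorname{tr}L^\sharp$, and $\Xi$ is an independent Gaussian vector. Changing variables from $Y(S)$ to $Y(T)$ gives
$$\varrho_T(y)=e^{-\int_S^T\operatorname{tr}(L+aH)}\;e^{-y\cdot H(T)y/2}\;\mathbb E\,\tilde\varrho_S\big(\Psi^{-1}(y-\Xi)\big).$$
The spectrum of $L^\sharp(-\infty)$ lies in the open right half-plane. So $\Psi^{-1}(y-\Xi)$ has bounded mean and covariance as $S\to-\infty$, and the last expectation tends to $c_-$. Hence $\Phi_T=\int_{-\infty}^T\operatorname{tr}(L+aH)\,dt$ converges, and
$$\varrho_T(y)=c_-\,e^{-\Phi_T}\,e^{-y\cdot H(T)y/2}.$$

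**The future.** Condition on $Y(T)=y\perp p(T)$ and on $\langle h-n,W\rangle=0$. On $[T,\infty)$, $Y$ is then the solution of slow growth described in (4). By (4) with $\kappa=0$, it has mean $O(|y|)$ and bounded variance, uniformly in large $T$. As above, $[T,\infty)$ contributes a factor $e^{o(1)(1+|y|^2)}$ to (13).

The variable $\langle h-n,W\rangle$ is independent of the past and has variance $v_T=\int_T^\infty|h|^2$. With $p=p(T)$ we have $\langle n,\dot h\rangle=p\cdot ap$. So (13) becomes
$$K(h)=\frac{p\cdot ap}{|p|\sqrt{2\pi v_T}}\;c_-e^{-\Phi_T}\int_{p^\perp}e^{-y\cdot H(T)y/2+o(1)(1+|y|^2)}\,dy.\tag{14}$$

**The limit.** Normalise $|\psi|=1$. The function $p$ is a decaying solution of $\dot p=-L^Tp$, and the stable space of $-L_+^T$ is $\mathbb R\psi$. So $p/|p|\to\pm\psi$ and $\frac d{dT}\log|p|\to-\lambda$. Hence $v_T\sim p\cdot ap/\lambda$. The first factor in (14) therefore tends to $(\lambda\,\psi\cdot a\psi/2\pi)^{1/2}$.

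The hyperplane $\psi^\perp$ is the stable space of $L_+$. By (12), $y\cdot H_+y$ is nonincreasing along $\dot y=L_+y$, so $H_+\ge0$ on $\psi^\perp$. Also by (12), $\psi\cdot H_+^{-1}\psi=-\psi\cdot a\psi/\lambda$. Therefore
$$\det(H_+|_{\psi^\perp})=\det H_+\;\psi\cdot H_+^{-1}\psi=|\det H_+|\;\psi\cdot a\psi/\lambda>0 .$$
The integral in (14) tends to $(2\pi)^{(d-1)/2}\det(H_+|_{\psi^\perp})^{-1/2}$. So $\Phi_T$ has a finite limit $\Phi_\infty$, and
$$K(h)=\frac\lambda{2\pi}\sqrt{\frac{\det H_-}{|\det H_+|}}\;e^{-\Phi_\infty}.$$
Finally, $\operatorname{tr}(L+aH)=\operatorname{div}(b+a\nabla U)(\varphi)$. ∎

## 7. Proof of Theorem 3

**(a)** Let $b^{(n)}\to b$ be perturbed drifts, with escape sets $\mathcal E_n$ and barriers $V_n$. Hyperbolic equilibria and compact pieces of their unstable manifolds vary continuously. So (H1) persists, and so do conditions (a)–(c) of (H2) at the continued saddles.

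For each $h=h_j$, apply the implicit function theorem of Lemma 4 with the same $\beta$ and with the drift as a parameter. This gives functions $G_n\to G$ in $C^2$ on a fixed ball of $\mathcal H$. The constants of Lemma 1 can be chosen uniformly in $n$. The proofs of Lemmas 2 and 5 pass to limits along sequences, and they are unchanged if the $n$-th equation has drift $b^{(n)}$.

By Lemma 5, near $h$ we have $\mathcal E_n=\{h+k:G_n(k)\ge0\}$. Since $DG(0)\ne0$, it follows that $\limsup V_n\le V$. By Lemma 2, instantons of $b^{(n)}$ converge to some $h=h_j$, along subsequences and after translation. In particular $V_n\to V$.

By minimality, these instantons lie on $\{G_n=0\}$, so their paths stay close to $\varphi$. Let $d_\infty$ be the upper limit at $+\infty$ of the distance from such a path to the continued saddle. It is small, and the formulas leading to (4) give $d_\infty\le Cd_\infty^2$. So $d_\infty=0$, which proves (H2).

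Choose the translate closest to $h$. It is orthogonal to $\dot h$. Near the origin, $\{G_n=0\}\cap\dot h^\perp$ is a graph over a fixed ball in $\mathcal H_0$. In this chart, $\frac12\|h+k\|^2$ converges in $C^2$ to a function whose Hessian at the centre is $(I-Q)|_{\mathcal H_0}>0$. So it is uniformly convex on a fixed smaller ball for large $n$.

Thus there is at most one instanton near $h$, up to translation. Its second variation is positive definite on a subspace of codimension one, so it is nondegenerate. This proves (H3).

Under (H4), the finitely many controls found at the end of Section 5 also work for $b^{(n)}$. Their cost is at most $V'<V_n$ for large $n$, so (H4) persists.

**(b)** For any instanton $h$, the function $p$ solves a linear ODE, so $h$ never vanishes. The conserved quantity $p\cdot b+\frac12|h|^2$ is zero. Hence $|\sigma^{-1}\dot\varphi|=|\sigma^{-1}b(\varphi)|\ne0$. The path $\varphi$ is injective and avoids $0$ and $x_*$, since otherwise deleting a piece would lower the cost.

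Fix one instanton $h$. Choose a bounded smooth $\vartheta\ge0$ that vanishes exactly on $\overline{\varphi(\mathbb R)}$ and has positive definite normal Hessian along $\varphi(\mathbb R)$. To construct it, take any nonnegative smooth function with this zero set, and add a rapidly convergent series of cut-off squared distances to arcs of the curve.

After the time change $dt'=(1+\eta\vartheta(x))\,dt$, the control problem for $(1+\eta\vartheta)b$ becomes the minimisation of
$$\tfrac12\int\big(1+\eta\vartheta(x^k)\big)|k|^2\,dt'\quad\text{over }k\in\mathcal E .$$
Its minimisers are the old instantons that run along our curve. Their speed is determined by the identity above, so they are the translates of $h$. Hypotheses (H1) and (H2) are unaffected, because the orbits and the linearisations at $0$ and $x_*$ are unchanged.

Both $\vartheta$ and $\nabla\vartheta$ vanish on the curve, so $L$, $p$ and $y^k$ are unchanged. Since $p\cdot b=-\frac12|h|^2$, formula (2) shows that the new second variation is
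$$\|k\|^2-Q(k)+\frac\eta2\int|h|^2\,D^2\vartheta(\varphi)[y^k,y^k]\,dt .$$
If it vanishes, then $Qk=k$ and $y=y^k=c(t)\dot\varphi$ for a scalar function $c$.

Test $Qk=k$ against $\sigma^{-1}(\dot z-Lz)$ with $z\in C_c^\infty$. This shows that $q=\sigma^{-T}k$ solves $\dot q=-L^Tq-\mathcal By$. The pair $(\dot\varphi,\dot p)$ solves the same linear system as $(y,q)$. So $q\cdot\dot\varphi-\dot p\cdot y$ is constant, and it is zero because it is square integrable. Substituting $y=c\dot\varphi$ gives $\dot c\,|\sigma^{-1}\dot\varphi|^2=0$. Hence $k\in\mathbb R\dot h$.

**(c)** By (a), it suffices to treat $\alpha=0$. Put $P(x)=x^4/4-x^2/2$. For a path coming from $1$,
$$\tfrac12\int_{-\infty}^tk^2=\tfrac12\int_{-\infty}^t\big(\dot x-P'(x)\big)^2+2\big(P(x(t))-P(1)\big).$$
An escaping path reaches $2$ or comes arbitrarily close to $0$. So $V=\frac12$, and the only instanton, up to translation, follows $\dot\varphi=P'(\varphi)$ from $1$ to $0$. Hypotheses (H1) and (H2) are immediate.

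At $\alpha=0$ the form $Q$ does not depend on $r$. So Theorem 2 with $U=2P$ gives (H3). For (H4), the zero control works unless $\chi(0)=0$, and in that case an arbitrarily small control works. ∎

## References

- [BA] G. Ben Arous, Méthodes de Laplace et de la phase stationnaire sur l'espace de Wiener, *Stochastics* 25 (1988).
- [BEGK] A. Bovier, M. Eckhoff, V. Gayrard, M. Klein, Metastability in reversible diffusion processes I, *J. Eur. Math. Soc.* 6 (2004).
- [BG] N. Berglund, B. Gentz, Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond, *Electron. J. Probab.* 18 (2013).
- [BLM] J.-F. Bony, D. Le Peutrec, L. Michel, Eyring–Kramers law for Fokker–Planck type differential operators, *J. Eur. Math. Soc.* 27 (2025).
- [Bo] C. Borell, The Brunn–Minkowski inequality in Gauss space, *Invent. Math.* 30 (1975).
- [BR] F. Bouchet, J. Reygner, Generalisation of the Eyring–Kramers transition rate formula to irreversible diffusion processes, *Ann. Henri Poincaré* 17 (2016).
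- [GSV] T. Grafke, T. Schäfer, E. Vanden-Eijnden, Sharp asymptotic estimates for expectations, probabilities, and mean first passage times in stochastic systems with small noise, arXiv:2103.04837.
- [HP] M. Högele, I. Pavlyukevich, The first passage problem for stable linear delay equations perturbed by power law Lévy noise, arXiv:1903.10975.
- [HV] J. Hale, S. Verduyn Lunel, *Introduction to Functional Differential Equations*, Springer, 1993.
- [Lin] X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, *Proc. Roy. Soc. Edinburgh A* 116 (1990).
- [Lip] D. Lipshutz, Exit time asymptotics for small noise stochastic delay differential equations, arXiv:1710.09771.
- [LMN] D. Le Peutrec, L. Michel, B. Nectoux, Eyring–Kramers formula for the mean exit time of non-Gibbsian elliptic processes: the non characteristic boundary case, arXiv:2509.17678.
- [LMS] C. Landim, M. Mariani, I. Seo, Dirichlet's and Thomson's principles for non-selfadjoint elliptic operators with application to non-reversible metastable diffusion processes, *Arch. Ration. Mech. Anal.* 231 (2019).
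- [LRS] S. Lee, M. Ramil, I. Seo, Eyring–Kramers law for the underdamped Langevin process, arXiv preprint, 2025.
- [LS] J. Lee, I. Seo, Non-reversible metastable diffusions with Gibbs invariant measure I, *Probab. Theory Related Fields* 182 (2022).
- [SBCD] I. Schwartz, L. Billings, T. Carr, M. Dykman, Noise induced switching and extinction in systems with delay, arXiv:1207.7278.
- [SGG] T. Schorlepp, T. Grafke, R. Grauer, Symmetries and zero modes in sample path large deviations, arXiv:2208.08413.
- [SS] M. Suarez, P. Schopf, A delayed action oscillator for ENSO, *J. Atmos. Sci.* 45 (1988).
- [SY] D. Siegmund, B. Yakir, Tail probabilities for the null distribution of scanning statistics, *Bernoulli* 6 (2000).
- [WZ] Y. Wang, L. Zhu, An Eyring–Kramers law for the hypoelliptic third-order Langevin diffusion, arXiv:2607.20882.
- [Z] J. Zabczyk, Exit problem for infinite dimensional systems, *Lecture Notes in Math.* 1236, Springer, 1987.
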